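\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoreme}{Th\'eor\`eme}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Finite time blow up for defocusing subcritical Schr\"odinger equations on spheres of high dimension\\[2mm]
\large Explosion en temps fini pour des \'equations de Schr\"odinger d\'efocalisantes sous-critiques sur les sph\`eres de grande dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a defocusing, energy subcritical Schr\"odinger equation with smooth nonlinearity can have smooth solutions which become unbounded in finite time, on the sphere or on the Euclidean space of any large dimension. The equation is scalar, Hamiltonian and gauge invariant. Its nonlinearity is specially constructed, and it may be taken asymptotically linear with all its derivatives bounded.

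\medskip\noindent{\bf R\'esum\'e.}
Nous montrons qu'une \'equation de Schr\"odinger d\'efocalisante, sous-critique pour l'\'energie et \`a non-lin\'earit\'e r\'eguli\`ere, peut avoir des solutions r\'eguli\`eres qui explosent en temps fini, sur la sph\`ere ou sur l'espace euclidien de toute dimension assez grande.
\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
Notons $M$ la sph\`ere $\Sp^d$ ou l'espace $\R^d$, et fixons $x_0\in M$. Les estimations multilin\'eaires de Burq, G\'erard et Tzvetkov~\cite{BGT1} conduisent \`a l'existence globale pour les \'equations de Schr\"odinger d\'efocalisantes sous-critiques sur $\Sp^3$. En grande dimension, les solutions r\'eguli\`eres ne sont pas toujours globales.

\begin{theoreme}
Il existe $d_0$ et $\beta>0$ ayant la propri\'et\'e suivante. Soit $d\geq d_0$ et soit $f_0\in C^\infty([0,\infty[;\R)$ telle que $f_0(|\zeta|^2)\zeta$ soit un symbole d'ordre au plus $3$. Il existe une fonction $g\in C^\infty([0,\infty[)$ croissante et uniform\'ement petite, telle que $(g(|\zeta|^2)-g(\infty))\zeta$ et toutes ses d\'eriv\'ees soient $O(|\zeta|^{-d/5})$ \`a l'infini, et une solution r\'eguli\`ere de
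$$i\p_tu+\Delta u=(f_0+g)(|u|^2)u$$
sur $[0,T[\times M$ v\'erifiant $|u(t,x_0)|\geq c(T-t)^{-\beta}$ pr\`es de $T$.
\end{theoreme}

La solution reste proche d'une onde lin\'eaire auto-similaire qui ne s'annule pas. Les hautes fr\'equences de cette onde sont absentes de la donn\'ee initiale. Chacune est \'emise par la non-lin\'earit\'e, depuis une sph\`ere o\`u le module de la solution a un point critique radial, puis se concentre en $x_0$.

\section{Introduction}
Let $M$ be the round sphere $\Sp^d$ or the space $\R^d$, let $x_0\in M$, and consider
\begin{equation}\label{nls}
i\p_tu+\Delta u=f(|u|^2)u,\qquad f\in C^\infty([0,\infty[;\R).
\end{equation}
The equation is defocusing if $f$ is nondecreasing. It is energy subcritical if $f(\rho)=O(\rho^\sigma)$ at infinity with $\sigma<2/(d-2)$. Burq, G\'erard and Tzvetkov developed their multilinear eigenfunction estimates~\cite{BGT1} in order to study~\eqref{nls}, and deduced global well-posedness in the defocusing subcritical case on $\Sp^3$ in~\cite{BGT2}. These estimates hold in every dimension (see~\cite{GZZ} for their sharp form). It is therefore natural to ask whether smooth solutions of defocusing subcritical equations are global in every dimension. We show that they are not.

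\begin{theorem}\label{th1}
There exist $d_0$ and $\beta>0$ such that the following holds for $d\geq d_0$. Let $f_0\in C^\infty([0,\infty[;\R)$ be such that $F_0(\zeta)=f_0(|\zeta|^2)\zeta$ satisfies
$$|\nabla^lF_0(\zeta)|\leq C_l(1+|\zeta|)^{3-l},\qquad l\geq0,\quad\zeta\in\mathbb C,$$
and let $\eta>0$. Then there is a nondecreasing $g\in C^\infty([0,\infty[)$, with $0\leq g\leq\eta$ and
\begin{equation}\label{decay}
\big|\nabla^l\big[(g(|\zeta|^2)-g(\infty))\zeta\big]\big|\leq C'_l(1+|\zeta|)^{-d/5},\qquad l\geq0,
\end{equation}
such that~\eqref{nls} with $f=f_0+g$ has a solution $u\in C^\infty([0,T[;H^\infty(M))$, $T<\infty$, which is radial about $x_0$ and satisfies, for $t$ close to $T$,
$$c(T-t)^{-\beta}\leq|u(t,x_0)|\leq\|u(t)\|_{L^\infty}\leq C(T-t)^{-\beta}.$$
\end{theorem}

The choices $f_0=0$ and $f_0(\rho)=(1+\rho)^\sigma$ give

\begin{corollary}\label{cor}
Let $d\geq d_0$. There is a bounded nondecreasing $f$, with all derivatives of positive order of $f(|\zeta|^2)\zeta$ bounded, for which a smooth solution of~\eqref{nls} on $\Sp^d$ blows up in finite time, in $L^\infty$ and in every $H^s$, $s>d/2$. For each $0<\sigma<2/(d-2)$, such a blow up also occurs for a nondecreasing $f$ uniformly close to $(1+\rho)^\sigma$.
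\end{corollary}

On $\R^d$, defocusing subcritical equations have global solutions in $H^1$ and $H^2$ in all dimensions~\cite{GV,Ka}, while global classical solutions were obtained in bounded ranges of dimensions (see for instance~\cite{TH}). On $\Sp^6$ the flow already fails to be uniformly continuous in $H^1$~\cite{BGT0}. To our knowledge, the known singularities of smooth solutions of defocusing Schr\"odinger equations with smooth nonlinearity are all energy supercritical~\cite{T2,MRRS,CGSS,OA}. The loss of regularity in~\cite{CDW} is due to a non-smooth nonlinearity, and the dispersive blow up of~\cite{BS} requires data which do not belong to $H^\infty$.

The closest result is Tao's blow up theorem for wave systems with bounded smooth nonlinearity in dimension $d\geq11$~\cite{T1}. We borrow from it the idea of building a nonlinearity which sustains a focusing wave. In~\cite{T1} the nonlinearity is a general map of the target space and is not required to be Hamiltonian, so it can be read off from a prescribed solution. Here the only freedom is one monotone function of $|u|^2$, and the solution cannot be prescribed. We use instead that an oscillating function of $|u|^2$ radiates only from the spheres where $\p_r|u|$ vanishes. The gain comes from the concentration of zonal waves at a pole, which is also the phenomenon that saturates the estimates of~\cite{BGT1} for $d\geq3$.

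The result has three limitations. We do not compute $d_0$. The perturbation in~\eqref{decay} is not claimed to satisfy symbol estimates of every order. Finally, the theorem does not decide global regularity for a prescribed nonlinearity such as $f(\rho)=\rho/(1+\rho)$. It shows that no proof can rest only on the sign, on the conservation laws and on bounds for the derivatives of the nonlinearity.

\section{A Self-Similar Linear Wave}
In this part we work on $\R^d$ with $t\leq0$. Set $r=|x|$ and
$$\xi=\frac{r^2}{2d},\qquad z=\xi+it\in\mathcal Q=\{\Re z\geq0,\ \Im z\leq0\},\qquad\Lambda=e^{2\pi}.$$
Let $\mathcal J(r)$ be the mean value of $e^{ir\theta_1}$ over $\theta\in\Sp^{d-1}$. Given $\beta>0$ and $a\in C_0^\infty(]0,\infty[)$, we put $b=\beta(1-i)$ and define solutions of the free equation by
$$W(t,x)=\int a(\omega)e^{-i\omega t}\mathcal J(\sqrt\omega\,r)\,d\omega,\qquad W_j(t,x)=\Lambda^{jb}W(\Lambda^jt,\Lambda^{j/2}x).$$
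We write $U_n=\sum_{j\leq n}W_j$ and $U=U_\infty$. Note that $W(t,\cdot)$ belongs to the Schwartz class.

\begin{lemma}\label{profile}
One can choose $\beta\in]0,1/50[$ and $a$ so that the following holds for all large $d$.
\begin{enumerate}
\item[(i)] The derivatives of order $\leq3$ of $W$ in $(t,\xi)$ are $O((1+|z|)^{-6})$.
\item[(ii)] For $n\in\mathbb Z\cup\{\infty\}$,
$$\tfrac12(|z|+\Lambda^{-n})^{-\beta}\leq|U_n|\leq2(|z|+\Lambda^{-n})^{-\beta},\qquad|\p_tU_n|\leq C(|z|+\Lambda^{-n})^{-\beta-1}.$$
\item[(iii)] There is $r_*>0$ such that at $(t,r)=(0,r_*)$,
$$\p_r|U|^2=0,\qquad\p_r^2|U|^2>0,\qquad\p_t|U|^2<0,\qquad m_*:=|U|^2\in[1/5,5].$$
At every other point of $\mathcal Q$ where $|U|^2=m_*$, we have $\p_\xi|U|^2\neq0$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} As $d\to\infty$, radial solutions become holomorphic functions of $z$, so we first construct the limit. For a small $\delta>0$ let
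$$\Phi(z)=z^{-b}\exp\big(i\beta(1+\delta)z^{-i}\big),\qquad\Psi=\log|\Phi|.$$
Write $z=|z|e^{-i\varphi}$ with $0\leq\varphi\leq\pi/2$. Then $|\Phi|=|z|^{-\beta}e^{O(\beta)}$, $\Psi(\Lambda z)=\Psi(z)-2\pi\beta$, and
\begin{equation}\label{dpsi}
\p_\xi\Psi=\frac\beta{|z|}\Big((1+\delta)e^{-\varphi}\cos(\log|z|-\varphi)-\cos\varphi-\sin\varphi\Big).
\end{equation}
The function $\Psi/\beta$ does not depend on $\beta$, and at $z=1$ we have $\p_t\Psi=-\beta$ and $\p_t\p_\xi\Psi=\beta(2+\delta)$. Hence there is a rectangle $D=\{|\xi-1|\leq c,\ -c\leq t\leq0\}$, independent of small $\delta$, on which $\p_t\Psi<0<\p_t\p_\xi\Psi$ and the oscillation of $\Psi$ is less than $\beta$. By~\eqref{dpsi} we can fix $\delta$ so small that $\{\p_\xi\Psi\geq0\}\subset\bigcup_n\Lambda^nD$.

On $D\cap\R$ we have $\p_\xi\Psi\geq0$ exactly on an interval $[\xi_*,1/\xi_*]$, whose ends are simple zeros. If $z\in D$ and $\p_\xi\Psi(z)=0$, then $\p_\xi\Psi(\xi)\geq0$. Therefore $\Psi(z)\geq\Psi(\xi)\geq\Psi(\xi_*)$, with equality throughout only for $z=\xi_*$. So $\xi_*$ is the only point of $\mathcal Q$ where $\Psi=\Psi(\xi_*)$ and $\p_\xi\Psi=0$. This is (iii) for $\Phi$.

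Expanding the exponential, we get $\Phi(z)=\int_0^\infty\mu(\omega)e^{-\omega z}d\omega$ for $\Re z>0$, with
$$\mu(\omega)=\omega^{b-1}\sum_{n\geq0}\frac{(i\beta(1+\delta))^n\,\omega^{in}}{n!\,\Gamma(b+in)}.$$
Since $1/\Gamma(b)=O(\beta)$ and $1/\Gamma(b+in)=O(e^{2n})$, the function $\mu$ and its derivatives are $O(\beta)$ on compact subsets of $]0,\infty[$. Moreover $\mu(\Lambda\omega)=\Lambda^{b-1}\mu(\omega)$. Take $a=\psi\mu$, where $\psi\in C_0^\infty(]0,\infty[)$ and $\sum_j\psi(\Lambda^{-j}\omega)=1$. Then $W^\infty(z)=\int a(\omega)e^{-\omega z}d\omega$ satisfies $\Phi(z)=\sum_j\Lambda^{jb}W^\infty(\Lambda^jz)$, and it satisfies (i) with a constant $O(\beta)$.

The density of $\sqrt d\,\theta_1$ is $c_d(1-x^2/d)_+^{(d-3)/2}$, which tends to the standard Gaussian in each Schwartz seminorm. Its Fourier transform is even. Hence $\mathcal J(\sqrt{2ds})\to e^{-s}$ in each Schwartz seminorm on $s\geq0$. Integrating by parts in $\omega$, we see that $W\to W^\infty$ in the weighted norm appearing in (i). Thus, for $d$ large depending on $\beta$, (i) holds with a constant $C\beta$, where $C$ is absolute. Also $U\to\Phi$ in $C^3_{\rm loc}(\mathcal Q\setminus\{0\})$.

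The bound on $\p_tU_n$ follows from (i). Let $m\leq n$ be such that $\Lambda^{-m}\leq|z|+\Lambda^{-n}<\Lambda^{1-m}$. Using the bound on the gradient of $W$ for $j\leq m$ and its decay for $j>m$, we find
$$U_n=\sum_{j\leq m}\Lambda^{jb}W(0)+O(\beta\Lambda^{m\beta}).$$
The same expansion holds for $\Phi(\Lambda^{-m})$, and $W(0)=W^\infty(0)$. So $U_n=\Phi(\Lambda^{-m})+O(\beta\Lambda^{m\beta})$, which gives (ii) if $\beta$ is small.

Finally, by (ii) the level sets considered in (iii) stay in a fixed compact subset of $\mathcal Q\setminus\{0\}$. For large $d$, the zeros of $\p_\xi|U|$ near $\xi_*$ form a curve parametrized by $t$, along which $|U|$ is strictly monotone. We define $r_*$ by its end at $t=0$, and (iii) follows from the corresponding property of $\Phi$.\qed

\section{Construction of the Solution}
We fix $\beta$ and $a$ as above, and then $d$ large. On $M$ we denote by $r$ the distance to $x_0$, and we define $z$ as before. Radial functions on $M$ and on $\R^d$ are identified for $r\leq1$.

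Writing the solution as $\varepsilon e^{-if_0(0)t}u$, we may assume that
$$|\nabla^lF_0(\zeta)|\leq C_l\varepsilon^2(1+|\zeta|)^{3-l},$$
with $\varepsilon\in]0,1]$ at our disposal. This only dilates the variable of $g$. We shall choose a large integer $J_0$ and then a small $\varepsilon$. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $d$ and on the number of derivatives involved, but not on $J_0$, on $\varepsilon$ or on the index $J$ below.

Fix an even $\chi\in C_0^\infty(]-1,1[)$ equal to $1$ on $[-\frac12,\frac12]$. Set $L=100^{1/\beta}$, $t_0=-8L\Lambda^{-J_0}$, and for $J\geq1$,
$$A_J=\Lambda^{\beta J},\quad h_J=A_J^{-1/2},\quad\Omega_J=\Lambda^JA_J,\quad n(J)=\lfloor(1+\beta)J\rfloor,\quad V_J=\chi(r)\sum_{0\leq j\leq n(J)}W_j.$$
The time frequencies of $V_J$ are $O(\Omega_J)$. A smooth function $G_J$ is called \emph{admissible} if it is nondecreasing, zero on $[0,1/10]$, constant on $[10,\infty[$, and
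\begin{equation}\label{adm}
|G_J^{(l)}|\leq B_l\,h_J^{d/2-6-2l},\qquad l\geq0.
\end{equation}
The constants $B_l$ depend only on $d$ and are specified in~\eqref{defG} below. We put
$$g_J(\rho)=\Lambda^JG_J(\rho/A_J^2),\qquad R_J(\zeta)=(g_J(|\zeta|^2)-g_J(\infty))\zeta.$$
Since $A_Jh_J^2=1$, we have for large $d$
\begin{equation}\label{RJ}
R_J(\zeta)=0\ \text{ if }|\zeta|^2\geq10A_J^2,\qquad g_J(\infty)+|\nabla^lR_J|\lesssim\Lambda^Jh_J^{d/2-8}\leq A_J^{-d/5}.
\end{equation}
Let $\theta(t)$ vanish for $t\leq3t_0/4$ and equal $1$ for $t\geq t_0/2$, with $|\theta^{(n)}|\lesssim|t_0|^{-n}$. We denote by $u_J$ the smooth radial solution of
$$i\p_tu+\Delta u=N_J(t,u):=\theta(t)F_0(u)+\sum_{J_0<j\leq J}g_j(|u|^2)u,\qquad u(t_0)=V_{\min(J,J_0)}(t_0).$$
By Moser's inequality, it can be continued as long as it stays bounded.

\begin{proposition}\label{main}
If $J_0$ is large and $\varepsilon$ is then small, there are admissible functions $G_J$, $J>J_0$, such that for all $J\geq J_0/2$ the solution $u_J$ exists on $[t_0,0]$ and satisfies there
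\begin{gather}
|u_J-V_J|\leq1,\qquad|\p_t(u_J-V_J)|\leq\Omega_J,\label{H1}\\
\|u_J(t)-u_{J-1}(t)\|_{L^2}\leq h_J^{-10}\Omega_J^{-d/4}.\label{H2}
\end{gather}
\end{proposition}

We first record some consequences of~\eqref{H1}. It gives $|u_J-\chi U_{n(J)}|\lesssim1$. By Lemma~\ref{profile}(ii),
\begin{equation}\label{weight}
1+|u_J|\simeq1+(|z|+\Omega_J^{-1})^{-\beta},\qquad|\p_tu_J|\lesssim\Omega_J+(|z|+\Omega_J^{-1})^{-\beta-1},
\end{equation}
and, for $j\geq J_0$,
\begin{align}
|u_J|^2&\leq A_j^2/10&&\text{if }|z|\geq L\Lambda^{-j},\label{low}\\
|u_J|^2&\geq10A_j^2&&\text{if }|z|\leq\Lambda^{-j}/L\ \text{ and }\ \Omega_J\geq L\Lambda^{j+1}.\label{high}
\end{align}

Theorem~\ref{th1} follows from Proposition~\ref{main}. Indeed, by~\eqref{RJ} the function $g=\sum_{J>J_0}g_J$ satisfies~\eqref{decay}, and $g\leq\eta$ if $J_0$ is large. By~\eqref{low} and uniqueness, $u_j=u_{J-1}$ on $[t_0,-L\Lambda^{-J}]$ for all $j\geq J>J_0$. So the $u_J$ define a smooth function $u$ on $[t_0,0[$, which solves~\eqref{nls} with $f=f_0+g$ for $t\geq t_0/2$. Letting $J\to\infty$ in~\eqref{weight}, we get $1+|u|\simeq1+|z|^{-\beta}$. A translation in time finishes the proof.

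We now turn to Proposition~\ref{main}, starting with $J\leq J_0$. We have $(i\p_t+\Delta)(\chi W_j)=XW_j$, where $X$ is a fixed first order operator with smooth coefficients supported in $r\leq1$. For $j\geq0$ we have $\|W_j(t)\|_{H^m}\lesssim\Lambda^{j(\beta+m/2-d/4)}$. By Duhamel's formula and $\|\cdot\|_{L^\infty}^2\lesssim\|\cdot\|_{L^2}\|\cdot\|_{H^d}$, the function $e_J=e^{i(t-t_0)\Delta}V_J(t_0)-V_J$ satisfies
$$|e_J|\lesssim|t_0|\Omega_J^{\beta+1/2},\qquad|\p_te_J|\lesssim|t_0|\Omega_J^{\beta+3/2}+\Omega_J^{\beta+1/2}.$$
As $J_0\to\infty$, these bounds are $o(1)$ and $o(\Omega_J)$, uniformly for $J_0/2\leq J\leq J_0$. Moreover $\|V_J-V_{J-1}\|_{L^2}\lesssim h_J^{-3}\Omega_J^{-d/4}$. For fixed $J_0$, the solutions $u_J$, $J\leq J_0$, tend to the linear ones in every Sobolev space as $\varepsilon\to0$. So for $J_0/2\leq J\leq J_0$ we obtain~\eqref{H2}, and~\eqref{H1} with an additional factor $1/2$ on the right.

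The induction step uses two regularity lemmas. The first says that $u_J$ oscillates in time no faster than $V_J$. The composition estimate in its proof is of the type studied in~\cite{AF}.

\begin{lemma}\label{time}
Suppose that $\Omega_J\geq\Lambda^{J_0}$ and that~\eqref{H1} holds on $I=[t_0,t_1]$, where $t_1\geq t_0/2$. Then $\|\p_t^nu_J\|_{L^\infty(I\times M)}\lesssim\Omega_J^{n+C_0}$ for all $n$, with $C_0$ independent of $n$.
\end{lemma}

\noindent{\bf Proof.} We drop the index $J$ in $u_J$, $N_J$ and $\Omega_J$. Let $I'$ be an interval of length between $1/\Omega$ and $2/\Omega$, and let $y:I'\to\mathbb C$ satisfy $|y'|\lesssim\Omega$. Let $F$ have bounded derivatives of orders $1$ to $n$ on the range of $y$. The chain rule and the Gagliardo--Nirenberg inequality, applied to $y'$ after rescaling $I'$ to unit length, give
\begin{equation}\label{comp}
\|\p_t^nF(y)\|_{L^2(I')}\lesssim\|\p_t^ny\|_{L^2(I')}+\Omega^{n-1}\|y'\|_{L^2(I')}.
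\end{equation}

Fix $x\in M$ and $I'\subset I$. By~\eqref{weight}, $1+|u|$ is comparable on $I'$ to a constant $w\lesssim|t|^{-\beta}$, and $|\p_tu|\lesssim\Omega w$. So~\eqref{comp} applies to $y=u/w$ and $F=w^{-3}F_0(w\,\cdot)$. For $R=\sum_{J_0<j\leq J}R_j$ there are two cases. Either $|z|\leq\Lambda^{-J}/L$ throughout $I'$, and then $R(u)=0$ by~\eqref{high}. Or $|z|\geq\Lambda^{-J}/(2L)$ throughout $I'$, and then $|\p_tu|\lesssim\Omega$, so that~\eqref{comp} applies to $y=u$ and $F=R$.

Set $y_n(t)=\|\p_t^nu(t)\|_{L^2(M)}$. For $t\leq3t_0/4$ we have $N(t,u)=0$, hence $y_n\lesssim\Omega^n$. For larger $t$ we cut $[t_0,t]$ into intervals $I'$ and integrate the preceding bounds in $x$. Since $|t|^{-2\beta}$ is square integrable, the $L^2$ energy inequality for $\p_t^nu$ gives, for $n\geq1$,
$$y_n(t)\lesssim\Omega^n+\|y_n\|_{L^2(t_0,t)}+\sum_{k<n}\Omega^{n-k}\|y_k\|_{L^2(t_0,t)}.$$
The mass $y_0$ is constant. By Gronwall's lemma and induction, $y_n\lesssim\Omega^n$ on $I$.

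Next we use the equation $\Delta u=N(t,u)-i\p_tu$. Moser's inequality gives $\|N(t,u)\|_{H^m}\lesssim\Omega^{m+3}\|u\|_{H^m}$. By interpolation, $\p_tu$ is controlled in $L^2_IH^{m-1}$ by $\p_t^mu\in L^2_IL^2$ and $u\in L^2_IH^m$. Induction on $m$ yields $\|u\|_{L^2_IH^m}\lesssim\Omega^{C_m}$. Interpolating once more,
$$\|\p_t^nu\|_{L^2_IH^d}\lesssim\|\p_t^{2n}u\|_{L^2_IL^2}^{1/2}\|u\|_{L^2_IH^{2d}}^{1/2}+\Omega^n\|u\|_{L^2_IH^d}\lesssim\Omega^{n+C}.$$
The lemma follows from the Sobolev inequalities in $t$ and in $x$.\qed

\medskip
We shall combine this with the Landau--Kolmogorov inequality in the following form. Suppose that $\|\p_s^nE\|_\infty\lesssim h^{-\kappa n-C}$ for all $n$, on a time interval of length at least $1$. Then for any fixed $\kappa'>\kappa$,
\begin{equation}\label{LK}
\|\p_s^nE\|_\infty\lesssim h^{-\kappa'n}\|E\|_\infty+h^{20}.
\end{equation}

Let now $J>J_0$, and assume that Proposition~\ref{main} is proved for the smaller indices. Write $h=h_J$. We rescale by setting
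$$\tilde u(s,\cdot)=\Lambda^{-Jb}u(\Lambda^{-J}s,\cdot),$$
and we multiply the metric of $M$ by $\Lambda^J=h^{-2/\beta}$. The resulting manifolds $M_J$ have uniformly bounded geometry. From now on $r$, $z$, $\Delta$ and the norms refer to $M_J$, unless we say otherwise. The rescaling turns $W_j$ into $W_{j-J}$ and $g_J$ into $G_J$. It turns $V_J-V_{J-1}$ into $\chi_JY$, where
$$\chi_J=\chi(\Lambda^{-J/2}r),\qquad Y=\sum_{n(J-1)<j\leq n(J)}W_{j-J}.$$
This is the wave that $G_J$ has to emit. Its spatial frequency is of order $1/h$.

We design $G_J$ from an earlier and smoother solution. Let $J'$ be the smallest integer such that $\Omega_{J'}\geq\Lambda^Jh^{-1/150}$, and let $v=\tilde u_{J'}$. Then $J_0/2\leq J'<J$, and $J-J'\to\infty$ with $J$. Summing~\eqref{H2} over the indices between $J'$ and $J$, we get for large $d$
\begin{equation}\label{close}
\|\tilde u_{J-1}(s)-v(s)\|_{L^2}\lesssim h^{-8}(\Lambda^J/\Omega_{J'})^{d/4}\leq h^{d/600-8}\leq h^{18}.
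\end{equation}
Let $\mathcal D=\{s\leq0,\ 1/L\leq|z|\leq L\}$. By~\eqref{low} and~\eqref{high}, $|v|^2\leq1/10$ for $|z|\geq L$, and $|v|^2\geq10$ for $|z|\leq1/L$.

\begin{lemma}\label{smooth}
On $\{s\leq0,\ |z|\leq L\}$ we have $|v|\lesssim h^{-1/100}$, and $|\p^\gamma v|\lesssim h^{-|\gamma|/100}$ for every space-time multi-index $\gamma\neq0$. Moreover $v\to U$ in $C^3(\mathcal D)$ as $J\to\infty$.
\end{lemma}

\noindent{\bf Proof.} By~\eqref{weight}, $|v|\lesssim h^{-\beta/150}$. Lemma~\ref{time} and~\eqref{LK}, with $\kappa=1/150$ and $\kappa'=1/120$, give $|\p_s^nv|\lesssim h^{-n/100}$ for $n\geq1$.

On $|z|\leq2L$ we have $|u_{J'}|\gtrsim A_J\gg A_{J'}$, so the terms $R_j(u_{J'})$ with $j\leq J'$ vanish. In this region $\Delta v=-i\p_sv+\tilde N(v)$, where $\tilde N$ is the rescaled sum of $F_0$ and a linear map. Its derivatives at $v$ are $O(\Lambda^{-J}A_J^2(1+|v|)^3)=O(1)$. We now use, on shrinking domains, the interior elliptic estimate
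$$\|\p_s^nv\|_{C^{m+1}}\lesssim\|\Delta\p_s^nv\|_{C^m}+\|\p_s^nv\|_{C^0}.$$
The bounds on $\p^\gamma v$ follow by induction on the number of space derivatives.

The function $\tilde V_{J'}$ satisfies the same bounds, and $|v-\tilde V_{J'}|\leq h^2$ by~\eqref{H1}. By interpolation, $v-\tilde V_{J'}\to0$ in $C^3(\mathcal D)$. Finally $\tilde V_{J'}\to U$ in $C^3(\mathcal D)$, by Lemma~\ref{profile}(i).\qed

\medskip
The main step is the following. We set $K=h^{-1-1/d}$.

\begin{proposition}\label{emit}
If $J$ is large, there is a real $G^0\in C_0^\infty(]1/6,6[)$ with the following properties.
\begin{enumerate}
\item[(a)] We have $|G^0|\leq h^{d/2-3}$. Its Fourier transform is $O(h^\infty|\nu|^{-\infty})$ for $|\nu|\geq C_*h^{-2}$, where $C_*$ depends only on $U$.
\item[(b)] We have $G^0(|v|^2)v=S+S'$ for $s\leq0$, where $S$ and $S'$ are radial and supported in $\mathcal D$, and
$$\|S(s)\|_{H^1}\lesssim h^{d/2-5},\qquad\|e^{K^{-2}\Delta}S'(s)\|_{L^2}\lesssim h^{d/2+10}.$$
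\item[(c)] The solution $\ell$ of $(i\p_s+\Delta_{\R^d})\ell=S$ on $\R^d$ which vanishes for $s\leq-L$ satisfies $|\ell-Y|\lesssim h^{10}$ for $s\leq0$.
\end{enumerate}
\end{proposition}

We postpone its proof to Section~\ref{sec4}, and complete the induction.

\medskip\noindent{\bf End of the proof of Proposition~\ref{main}.} Fix a real even Schwartz function $k$ whose Fourier transform equals $1$ on $[-C_*,C_*]$, and put $k_h=h^{-2}k(\cdot/h^2)$. Fix a real $\chi_0\in C_0^\infty(]1/8,8[)$ equal to $1$ on $[1/6,6]$. Fix a smooth nondecreasing $H$, zero on $[0,1/10]$ and constant on $[10,\infty[$, with $H'\geq1$ on $[1/8,8]$. We set
\begin{equation}\label{defG}
G_J=\chi_0\,(k_h*G^0)+h^{d/2-6}H.
\end{equation}
By (a), the first term equals $G^0+O(h^\infty)$, and its $l$-th derivative is $O(h^{d/2-3-2l})$ with a constant depending only on $k$, $\chi_0$ and $l$. So $G_J$ is nondecreasing, and~\eqref{adm} holds with constants $B_l$ depending only on $k$, $\chi_0$ and $H$. These constants are thus fixed before the induction starts, and no other constant deteriorates along it.

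Let $\mathcal E_J=(u_J-V_J)-(u_{J-1}-V_{J-1})$. We claim that, in the original variables,
\begin{equation}\label{boot}
|\mathcal E_J|\leq h,\qquad|\p_t\mathcal E_J|\leq h\Omega_J\qquad\text{on }[t_0,0].
\end{equation}
Since $\sum_{j>J_0}h_j\leq1/2$, this bound and the previous ones imply~\eqref{H1}. For $t\leq-L\Lambda^{-J}$ we have $u_J=u_{J-1}$ by~\eqref{low}, and Lemma~\ref{profile}(i) gives~\eqref{boot} with $O(h^9)$ in place of $h$. By continuity, it is enough to assume~\eqref{boot} up to some later time $t_1\leq0$ and to improve it. Under this assumption Lemma~\ref{time} applies to $u_J$. All estimates below are for $s\in[-2L,\Lambda^Jt_1]$.

The difference $w=\tilde u_J-\tilde u_{J-1}$ vanishes for $s\leq-L$ and solves
$$(i\p_s+\Delta)w=G_J(|v|^2)v+S'',$$
where, with $\tilde N_{J-1}$ the rescaled nonlinearity,
$$S''=\big[\tilde N_{J-1}(\tilde u_J)-\tilde N_{J-1}(\tilde u_{J-1})\big]+\big[G_J(|\tilde u_J|^2)\tilde u_J-G_J(|v|^2)v\big].$$
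On the range of these functions, the Lipschitz constant of $\tilde N_{J-1}$ is $O(\Lambda^{-J}\Omega_J^{2\beta})=O(h^{90})$. That of $G_J(|\zeta|^2)\zeta$ is $O(h^{d/2-8})$. By~\eqref{close},
$$\|S''\|_{L^2}\lesssim h^{90}\|w\|_{L^2}+h^{d/2+10}.$$
We also have $\|G_J(|v|^2)v\|_{L^2}\lesssim h^{d/2-7}$. Gronwall's lemma therefore gives
$$\|w\|_{L^2}\lesssim h^{d/2-7},\qquad\|S''\|_{L^2}\lesssim h^{d/2+10}.$$
In the original variables the first bound reads $O(h^{-9}\Omega_J^{-d/4})$, which proves~\eqref{H2}.

By (b), $\|\ell\|_{H^1}\lesssim h^{d/2-5}$. The difference $(i\p_s+\Delta)(\chi_J\ell)-S$ is bounded pointwise by $C\Lambda^{-J/2}(|\ell|+|\nabla\ell|)$, and $\Lambda^{-J/2}\leq h^{50}$. Hence
$$(i\p_s+\Delta)(w-\chi_J\ell)=h^{d/2-6}H(|v|^2)v+S'+O_{L^2}(h^{d/2+10}).$$
By Lemma~\ref{smooth}, the first term on the right is $O(h^{d/2-6-d/100})=O(h^{10})$ in $H^d$, which embeds in $L^\infty$. The operator $e^{K^{-2}\Delta}$ maps $L^2$ to $L^\infty$ with norm $O(K^{d/2})=O(h^{-d/2-1/2})$. So, with $\Pi=e^{2K^{-2}\Delta}$, Duhamel's formula and (b) give $\|\Pi(w-\chi_J\ell)\|_\infty\lesssim h^9$.

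Let $E=w-\chi_JY$, which is the rescaled $\mathcal E_J$. Since $\Pi$ is a contraction of $L^\infty$, property (c) gives
$$\|\Pi E\|_\infty\lesssim h^9.$$
To treat the high frequencies, we write
$$\|(1-\Pi)E\|_\infty\leq2K^{-2}\|\Delta E\|_\infty\leq2K^{-2}\big(\|\p_sE\|_\infty+\|(i\p_s+\Delta)E\|_\infty\big).$$
The last norm is $O(h^{10})$, by the bounds on $\tilde N_{J-1}$ and $G_J$ and since $|Y|+|\nabla Y|\lesssim h^{-2}$. By Lemma~\ref{time} and~\eqref{LK} with $\kappa=2$,
$$\|\p_sE\|_\infty\lesssim h^{-2-1/d}\|E\|_\infty+h^{20}.$$
Altogether $\|E\|_\infty\lesssim h^9+h^{1/d}\|E\|_\infty$. Hence $\|E\|_\infty\lesssim h^9$ and $\|\p_sE\|_\infty\lesssim h^6$. In the original variables, this is~\eqref{boot} with $O(h^6)$ in place of $h$. The bootstrap closes if $J_0$ is large.\qed

\section{Emission from a Critical Sphere}\label{sec4}
In this part we prove Proposition~\ref{emit}. We can write
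\begin{equation}\label{Y}
Y(s,r)=h^{2-2\beta}\int\alpha(h^2\omega)e^{-i\omega s}\mathcal J(\sqrt\omega\,r)\,d\omega,
\end{equation}
where $\alpha$ stays in a bounded subset of $C_0^\infty(]0,\infty[)$.

Let $P(s,r)=|v|^2$. By Lemma~\ref{profile}(iii) and Lemma~\ref{smooth}, there is a fixed neighbourhood $\mathcal U=\{-c_0\leq s\leq0,\ |r-r_*|\leq c_1\}$ with the following properties.
\begin{enumerate}
\item In $\mathcal U$ we have $-\p_sP\gtrsim1$ and $\p_r^2P\gtrsim1$, and $\p_rP$ vanishes exactly on a curve $r=r(s)$.
\item On $\mathcal D\setminus\mathcal U$ we have $|\p_rP|\gtrsim r$ wherever $P$ is close enough to $m_*$.
\end{enumerate}
Put $r_h=r(0)$ and $p(s)=P(s,r(s))$. Then $-p'\gtrsim1$ and $p(0)\to m_*$.

Denote by $\mathcal S$ the class of functions whose derivatives of order $n$ are $O(h^{-n/20})$ for all $n\geq0$. By Lemma~\ref{smooth}, $v$ and its derivatives of order $\leq3$ belong to $\mathcal S$ on $\mathcal D$. By implicit differentiation, $r'$, $p'$ and $p''$ belong to $\mathcal S$.

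We define $G^0$ by
\begin{equation}\label{G0}
G^0(p(h\tau))=2\lambda\Re\big(\psi(\tau)e^{i\phi(\tau)/h}\big),\qquad\lambda=h^{d/2-2-2\beta},\qquad\phi(\tau)=\frac{r_h^2}{4\tau},
\end{equation}
and by $G^0=0$ elsewhere. The amplitude $\psi$ will be chosen below. It is bounded in $C^\infty$ and supported in $\{-r_h/(2\sqrt\sigma):\sigma\in\operatorname{supp}\alpha\}$. Thus
$$G^0(p(0)+hy)=2\lambda\Re\big(\psi_1(y)e^{i\phi_1(y)/h}\big),$$
where $\psi_1$ is bounded in $C_0^\infty(]0,\infty[)$. On its support $\phi_1$ is bounded in $C^\infty$, and $|\phi_1'|$ lies between two positive constants depending only on $U$. Integration by parts gives (a). Dividing repeatedly by $\phi_1'$, we also find, for every $n$, a function $G^n$ supported in $\operatorname{supp}G^0$ such that
\begin{equation}\label{anti}
G^0=(G^n)^{(n)}+O(\lambda h^n),\qquad|G^n|\lesssim\lambda h^{2n}.
\end{equation}

\medskip\noindent{\bf Proof of (b).} With $\delta=h^{19/20}$, we set
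$$S=\chi\Big(\frac{r-r_h}\delta\Big)\chi\Big(\frac s{c_0}\Big)G^0(P)v,\qquad S_0=\chi\Big(\frac r\delta\Big)G^0(P)v,$$
$$S_1=G^0(P)v-S-S_0,\qquad S'=S_0+S_1.$$
On the support of $S$ we have $P-p(0)\simeq h$ and $P(0,r)-p(0)=O(\delta^2)$, hence $-s\simeq h$. So $S$ is smooth and compactly supported in $s<0$, and $\|S(s)\|_{H^1}\lesssim\lambda h^{-2}\leq h^{d/2-5}$. Next, $\|S_0(s)\|_{L^2}\lesssim\lambda\delta^{d/2}\leq h^{d/2+10}$.

We claim that $|\p_rP|\gtrsim\delta$ wherever $P\in\operatorname{supp}G^0$ and the cutoff defining $S_1$ is nonzero. Outside $\mathcal U$ this follows from property~2, since $r\geq\delta/2$. In $\mathcal U$ it follows from property~1 if $|r-r(s)|\geq\delta/4$. If $|r-r(s)|\leq\delta/4$, then $p(s)-p(0)=O(h)$, so $s=O(h)$ and $|r-r_h|\leq\delta/2$. At such a point the cutoff vanishes, and the claim is proved.

We now pair $S_1(s)$ with $\varphi=e^{K^{-2}\Delta}\varphi_0$, where $\|\varphi_0\|_{L^2}=1$. Thus $\|\nabla^n\varphi\|_{L^2}\lesssim K^n$. We use~\eqref{anti} and the identity
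$$(G^n)^{(n)}(P)=\big((\p_rP)^{-1}\p_r\big)^nG^n(P),$$
and we integrate by parts $n$ times in polar coordinates. Each factor $(\p_rP)^{-1}$ costs $\delta^{-1}$. A derivative costs $K$ when it falls on $\varphi$. It costs at most $\delta^{-1}\leq K$ when it falls on the cutoffs, on the volume element, on $v$ or on a coefficient. The pairing is therefore
$$O\big(\lambda(h^2\delta^{-1}K)^n+\lambda h^n\big)=O\big(\lambda h^{n(1/20-1/d)}\big).$$
Taking $n$ large proves (b).\qed

\medskip\noindent{\bf Proof of (c).} First let $r\geq r_h/2$. The radial Sobolev inequality gives $|\ell|\lesssim\|\ell\|_{H^1}\lesssim h^{d/2-5}$, and Lemma~\ref{profile}(i) gives $|Y|\lesssim h^{12-2\beta}$. So (c) holds in this region.

Now let $r<r_h/2$. Write $\hat S(\omega,\cdot)=\int e^{i\omega s}S(s,\cdot)\,ds$, and let $\mathcal G_\omega$ be the kernel of $(-\Delta_{\R^d}-\omega-i0)^{-1}$. Since $\ell$ vanishes in the past,
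$$\ell(s,\cdot)=-\frac1{2\pi}\int e^{-i\omega s}\,\mathcal G_\omega*\hat S(\omega,\cdot)\,d\omega.$$
The support of $S$ lies at a fixed distance from the ball $r<r_h/2$. For $\omega<0$ the kernel decays exponentially, so these frequencies contribute $O(\lambda)$. For $\omega>0$, the function $-\mathcal G_\omega*\hat S$ is a smooth radial solution of the Helmholtz equation in the ball. It therefore equals $q(\omega)\mathcal J(\sqrt\omega\,r)$, with
$$q(\omega)=-|\Sp^{d-1}|\iint e^{i\omega s}\mathcal G_\omega(r)S(s,r)\,r^{d-1}\,dr\,ds.$$
In view of~\eqref{Y} and $|\mathcal J|\leq1$, it remains to choose $\psi$ so that
\begin{equation}\label{goal}
\int_0^\infty\big|q(\omega)-2\pi h^{2-2\beta}\alpha(h^2\omega)\big|\,d\omega\lesssim h^{10}.
\end{equation}

On the support of $S$, define $s'=s'(s,r)$ by $p(s')=P(s,r)$. Then $\p_ss'=1+o(1)$, and $G^0(P)$ is given by~\eqref{G0} with $\tau=s'/h$. Put $\sigma=h^2\omega$. Integrating by parts in $s$, we find $q(\omega)=O(h^\infty(1+\omega)^{-\infty})$ unless $\sigma$ lies in a fixed compact interval $\Sigma\subset]0,\infty[$, which we take to contain $\operatorname{supp}\alpha$. For $\sigma\in\Sigma$ we use the asymptotics of Hankel functions,
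$$\mathcal G_\omega(r)=c_d\,\omega^{(d-3)/4}r^{-(d-1)/2}e^{i\sqrt\omega\,r}\big(1+\mathfrak h(\sqrt\omega\,r)\big),$$
where $c_d\neq0$ and $\mathfrak h$ is a symbol of order $-1$.

We change variables from $(s,r)$ to $(s',r)$. Solving $P(s,r)=p(s')$ for $s$ gives $s=s'+Q(s',r)$, where the derivatives of order $\leq2$ of $Q$ belong to $\mathcal S$. On the curve $r=r(s')$ we have
$$Q=\p_rQ=0,\qquad\p_r^2Q=-\p_r^2P/\p_sP\gtrsim1.$$
Put $s'=h\tau$ and $r=r_h+h\rho$, so that $|\rho|\leq h^{-1/20}$. The function $\rho_0(\tau)=(r(h\tau)-r_h)/h$ is bounded in $C^\infty$. By Taylor's formula,
$$h^{-2}Q=\kappa_h(\rho-\rho_0(\tau))^2+O(h^{4/5}),\qquad\kappa_h\simeq1,$$
where $\kappa_h$ is a constant and the remainder is estimated in $C^\infty$ of the variables $(\tau,\rho)$. Consequently
$$q(\omega)=\lambda h^{2-(d-3)/2}e^{i\sqrt\sigma\,r_h/h}\int e^{i\sigma\tau/h}B(\tau,\sigma)\,2\Re\big(\psi(\tau)e^{i\phi(\tau)/h}\big)\,d\tau,$$
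where
$$B(\tau,\sigma)=\int e^{i\sigma\kappa_h(\rho-\rho_0(\tau))^2+i\sqrt\sigma\rho}\big(B_0(\sigma)+O(h^{1/2})\big)\chi(h^{1/20}\rho)\,d\rho.$$
Here $B_0$ is bounded in $C^\infty$, the remainder is again estimated in $C^\infty$, and $|B_0|\simeq1$ because $|v(0,r_h)|\simeq1$. The phase in $\rho$ is a nondegenerate quadratic polynomial. So $B$ is bounded in $C^\infty$, and evaluating the Gaussian integral gives $|B|\simeq1$. Note that $B$ does not depend on $\psi$.

In the integral over $\tau$, the phase $\sigma\tau-\phi(\tau)$ has no critical point, and the corresponding term is $O(h^\infty)$. The phase $\sigma\tau+\phi(\tau)$ has the single nondegenerate critical point $\tau_\sigma=-r_h/(2\sqrt\sigma)$ in $\tau<0$, with critical value $-r_h\sqrt\sigma$. This cancels the oscillating factor in front of the integral. Moreover $\lambda h^{2-(d-3)/2}h^{1/2}=h^{2-2\beta}$. The stationary phase formula~\cite[Theorem 7.7.5]{Ho} thus gives, for every $N$,
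$$q(\omega)=h^{2-2\beta}\Big(\sum_{j<N}h^j(L_j\psi)(\tau_\sigma)+O(h^N)\Big),\qquad\sigma\in\Sigma.$$
The $L_j$ are differential operators with coefficients bounded in $C^\infty$, and $L_0$ is multiplication by a function of modulus $\simeq1$.

We take $N=11$ and $\psi=\sum_{j<N}h^j\psi^{(j)}$, where the amplitudes $\psi^{(j)}$ are defined by
$$(L_0\psi^{(0)})(\tau_\sigma)=2\pi\alpha(\sigma),\qquad L_0\psi^{(j)}=-\sum_{l=1}^jL_l\psi^{(j-l)}\quad(j\geq1).$$
They are bounded in $C^\infty$ and supported in $\{\tau_\sigma:\sigma\in\operatorname{supp}\alpha\}$, as required in~\eqref{G0}. With this choice, $q(\omega)=2\pi h^{2-2\beta}\alpha(\sigma)+O(h^{13-2\beta})$ for $\sigma\in\Sigma$. The corresponding interval of $\omega$ has length $O(h^{-2})$, and~\eqref{goal} follows. This completes the proof of Proposition~\ref{emit}, and hence of Theorem~\ref{th1}.\qed

\end{document}
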